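\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbf{R}}
\newcommand{\WF}{\mathrm{WF}_{\mathrm{A}}}
\newcommand{\Mi}{M_1^{\mathrm{int}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}

\title[Injectivity of the light ray transform]{Injectivity of the light ray
transform on analytic and generic Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the light ray transform is injective on compactly supported
functions on every real analytic globally hyperbolic spacetime of dimension at
least three with a non-compact Cauchy surface. In dimensions four and higher, it
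is injective on symmetric tensor fields of every order, up to the natural gauge.
Conjugate points and trapping are allowed, and no symmetry or convex foliation
is needed. On a compact cylinder, the same holds for all analytic metrics and
for generic smooth ones. We apply this to the recovery of time-dependent
potentials in the wave equation.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $g$ be a Lorentzian metric of signature $(-,+,\dots,+)$ on a manifold of
dimension $1+n$, $n\ge2$. The light ray transform of a symmetric $m$-tensor
field $f$ is
\[
Lf(\gamma)=\int\langle f(\gamma(s)),\dot\gamma^m(s)\rangle\dd s,
\]
where $\gamma$ is an affinely parametrized null geodesic. Write $dv$ for the
symmetrized covariant derivative of $v$, and $gw$ for the symmetric product of
$g$ and $w$. Since $\langle dv,\dot\gamma^m\rangle$ is the derivative of
$\langle v,\dot\gamma^{m-1}\rangle$, the transform vanishes on the \emph{gauge
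fields} $dv+gw$, provided that $v=0$ near the ends of $\gamma$. The injectivity
problem asks whether these make up the whole kernel. For $m=0$, the question is
whether $Lf=0$ implies $f=0$.

Our motivation is the Lorentzian Calder\'on problem of recovering time-dependent
coefficients of a wave equation. Boundary measurements determine the light ray
transform of the potential \cite{S89,OSSU}. For $m=2$, $L$ describes the first
order effect of a perturbation of the metric on light rays; see \cite{LOSU1}
for an application to cosmology.

In Minkowski space, $L$ can be analyzed with the Fourier transform
\cite{S89,LOSU1}. Feizmohammadi, Ilmavirta and Oksanen \cite{FIO} proved
injectivity on functions for stationary metrics with a convex foliation. They
also treated tensors for static metrics whose spatial X-ray transform is
injective up to gauge. The closest earlier result is due to Stefanov \cite{S17},
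who proved support theorems for functions on analytic manifolds foliated by
strictly null-convex timelike hypersurfaces. Mazzucchelli, Salo and Tzou
\cite{MST} extended the method to analytic double fibrations; see the recent
survey \cite{JR}. Such foliations need not exist, and singularities at conjugate
points can cancel in $Lf$ \cite{LOSU2}. To our knowledge, injectivity without
assumptions of this kind has been open, even for functions and analytic metrics.
We settle the analytic case here.

Fix a compact connected $n$-manifold $N_1$ with non-empty boundary, and a compact
domain $N$ with smooth boundary in its interior. Set
\[
M=[a,b]\times N,\qquad M_1=[a-1,b+1]\times N_1,
\]
and denote the first coordinate by $t$. Let $\mathcal G$ be the set of smooth
Lorentzian metrics on $M_1$ for which $\mathrm dt$ is timelike, with the
$C^\infty$ topology. We orient time so that $t$ increases to the future. We call
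$g$ analytic if it is so in some real analytic atlas on the interior $\Mi$.
Neither $t$ nor $\partial N$ has to be analytic.

\begin{definition}
A \textbf{ray} is a null geodesic segment in $\Mi$ with both endpoints outside
$M$. We say that $L$ is \textbf{s-injective} on $m$-tensors if the following
holds. Every distributional symmetric $m$-tensor field $f$ supported in $M$,
with $Lf=0$ on all rays, equals $dv+gw$ for some $v$, $w$ supported in $M$.
\end{definition}

Throughout the paper, we assume that
\begin{equation}\label{dim}
m=0,\ n\ge2,\qquad\text{or}\qquad m\ge1,\ n\ge3.
\end{equation}

\begin{theorem}\label{thm_an}
If $g\in\mathcal G$ is analytic, then $L$ is s-injective.
\end{theorem}

\begin{corollary}\label{cor}
Let $(X,g)$ be a connected, real analytic, globally hyperbolic spacetime with a
non-compact Cauchy surface. If $f$ has compact support and $Lf=0$ on all
inextendible null geodesics, then $f=dv+gw$ with $v$, $w$ compactly supported.
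\end{corollary}

\noindent\textbf{Example 1.} The corollary applies to the exterior of a
subextremal Kerr black hole. It also applies to $-\mathrm dt^2+h$ for every
complete non-compact analytic Riemannian metric $h$, and to analytic
time-dependent deformations of these that stay globally hyperbolic.

\medskip
\noindent\textbf{Example 2.} Non-compactness cannot be dropped. On
$\R\times S^n$, a light ray through $(t,y)$ passes through $(t-\pi,-y)$.
Therefore $L$ annihilates $u(t,y)-u(t-\pi,-y)$ for every $u\in C_0^\infty$.
The condition $n\ge2$ is needed too, since $L\Box u=0$ in $\R^{1+1}$.

\begin{theorem}\label{thm_gen}
There is a dense $G_\delta$ set $\mathcal G_s\subset\mathcal G$, containing all
analytic metrics, such that $L$ is s-injective for every $g\in\mathcal G_s$ and
every $m$ allowed by \eqref{dim}.
\end{theorem}

We turn to the wave equation. Let $\mathcal C_V$ be the set of Cauchy data, on
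the whole of $\partial M$, of the solutions $u\in H^1(M)$ of $(\Box_g+V)u=0$.
The normal derivative is understood in the weak sense.

\begin{theorem}\label{thm_C}
Let $g\in\mathcal G_s$ and $V_1,V_2\in C(M)$. If
$\mathcal C_{V_1}=\mathcal C_{V_2}$, then $V_1=V_2$.
\end{theorem}

For lateral data, we take instead $M=\R\times N$ and $M_1=\R\times N_1$, and
fix a Riemannian metric $h$ on $N_1$.

\begin{definition}
A smooth Lorentzian metric on $\R\times N_1$ is \textbf{admissible} if
$\mathrm dt$ is timelike, all vectors $\partial_t+Y$ with $|Y|_h\le1$ are
timelike, and every null geodesic through a point of $\R\times N$ leaves this
set in both directions.
\end{definition}

The admissible metrics form an open set in the Whitney $C^\infty$ topology. The
Dirichlet-to-Neumann map $\Lambda_V$ sends
$\phi\in C_0^\infty(\R\times\partial N)$ to $\partial_\nu u$. Here
$(\Box_g+V)u=0$, $u=\phi$ on the boundary, and $u=0$ for $t\ll0$.

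\begin{theorem}\label{thm_DN}
Let $g$ be admissible, $V_1,V_2\in C^\infty(\R\times N)$, and
$\Lambda_{V_1}=\Lambda_{V_2}$. Then $V_1=V_2$ in each of the following cases.

(a) The metric $g$ is analytic, and $V_1=V_2$ for $t\ll0$.

(b) We have $n\ge3$, $V_1-V_2$ is bounded, and $g$ belongs to a certain residual
set of admissible metrics, which does not depend on the potentials.
\end{theorem}

For the Minkowski metric, Theorem~\ref{thm_C} is due to Isakov \cite{I}. With
lateral data, uniqueness is known for coefficients analytic in time \cite{E},
and for products with a simple spatial factor \cite{KO}. Alexakis,
Feizmohammadi and Oksanen \cite{AFO1,AFO2} proved it for smooth metrics under
curvature bounds, and near the Minkowski metric. Theorems~\ref{thm_C} and
\ref{thm_DN} need no curvature bounds and no analyticity of the potentials. They
do not contain the results of \cite{AFO1,AFO2}, which use lateral data over a
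finite time only. We also leave open the injectivity of $L$ for \emph{all}
smooth metrics, and the case $m\ge1$, $n=2$.

The method comes from the work of Stefanov and Uhlmann \cite{SU} on Riemannian
manifolds. They showed, by the complex stationary phase method, that the data
near one good geodesic remove a covector from the analytic wave front set,
modulo gauge. They then continued the potential of the gauge field analytically,
and passed from analytic metrics to generic ones. They assume a good geodesic
for every covector. This is impossible here, since no light ray is normal to a
timelike covector. However, as in the support theorems of \cite{BQ,KS,S17}, it
is enough to deal with normals to the support.

The main new step is Proposition~\ref{pr_ray}: every compact set is touched by
some light ray at exactly one point, with a spacelike normal. We find that ray
near a generator of the boundary of the causal future of the set. The absence of
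conjugate points on such generators is the principle behind Penrose's
singularity theorem \cite{P}, and it was used in inverse problems in \cite{KLU}.

\section{Preliminaries}

\subsection{Exterior normals and analytic singularities.}
A covector $\xi\ne0$ at a point $x$ of a closed set $K$ is an \emph{exterior
normal} if $\xi=\mathrm d\Theta(x)$ for a real $C^2$ function $\Theta$ whose
restriction to $K$ has a local maximum at $x$. We use the following facts from
\cite[Sections~8.5 and 8.6]{H}.

\begin{itemize}
\item[(H1)] Exterior normals of $\supp f$ belong to the analytic wave front set
$\WF(f)$.
\item[(H2)] (Bony) If a smooth vector field is annihilated by all exterior
normals of $K$, then its local flow preserves $K$.
\item[(H3)] For an analytic differential operator $P$, we have
$\WF(Pf)\subset\WF(f)$. If $P$ is scalar, the two sets agree outside its
characteristic set.
\end{itemize}

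The next lemma is Sj\"ostrand's characterization of $\WF$
\cite[Section~6]{Sj}. The version for systems with several phases is established
at the end of the proof of \cite[Proposition~2]{SU}.

\begin{lemma}\label{lem_FBI}
Let $\alpha=(y,\zeta)$ vary near $\alpha_0=(x_0,\xi^0)$, $\xi^0\neq0$. Let
$\psi_p(x,\alpha)$ be finitely many analytic functions such that, for real
arguments,
\[
\psi_p=-\zeta\cdot(x-y)+O(|x-y|^2),\qquad \Im\psi_p\ge|x-y|^2/C.
\]
Let $B_p(x,\alpha;\lambda)$ be rows of classical analytic symbols of order zero
whose leading terms at $(x_0,\alpha_0)$ have trivial common kernel. Suppose that
a vector valued distribution $f$ satisfies
\[
\int e^{\ii\lambda\psi_p}B_pf\,\chi\dd x=O(e^{-\lambda/C}),\qquad
\lambda\to\infty,
\]
for all $p$, uniformly for real $\alpha$ near $\alpha_0$, where $\chi$ is a
cut-off equal to $1$ near $x_0$. Then $\alpha_0\notin\WF(f)$.
\end{lemma}

\subsection{The manifold of light rays.}
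Let $\gamma_0:[s_-,s_+]\to\Mi$ be a null geodesic. It is embedded because $t$ is
monotone on it. Choose a spacelike hypersurface $S$ crossing it, with future
unit normal $\nu$. The nearby null geodesics are those with initial data
$(z,\nu+\omega)$, where $(z,\omega)$ lies in the unit sphere bundle of $S$. We
consider all of them on the same parameter interval. They form a manifold
$\Gamma$ of dimension $2n-1$. The map $(\gamma,s)\mapsto\gamma(s)$ is a
submersion. Therefore $Lf$ is a well defined distribution on $\Gamma$ whenever
$f$ is a distribution vanishing near the endpoints.

Variations of $\gamma$ through null geodesics give exactly the Jacobi fields $J$
with $g(J',\dot\gamma)=0$. We call them \emph{null variations}. They represent
the vectors tangent to $\Gamma$, with $J=\dot\gamma$ representing zero. The
number $g(J,\dot\gamma)$ is constant along $\gamma$. Evaluating it on $S$, we
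get the canonical contact form of the sphere bundle. Thus
\[
\mathcal H=\{J;\ g(J,\dot\gamma)=0\}
\]
is a contact distribution on $\Gamma$, as is well known from the work of Low
\cite{Lo}. It is bracket generating since $n\ge2$.

\subsection{Local potentials.}
Since $L(gw)=0$, we may replace all tensors by their trace-free parts.
Trace-free $m$-tensors can be identified with homogeneous polynomials of degree
$m$ in a vector $\theta$, modulo $g(\theta,\theta)$. For trace-free $v$, let $Dv$
be the trace-free part of $dv$. A \emph{potential} of $f$ is a distribution $v$
with $Dv=f$. For $m=0$, we set $D=0$ on the zero bundle, so having a potential
means vanishing.

The symbol $\sigma(\xi)$ of $D$ is multiplication by $\xi\cdot\theta$. A
non-degenerate quadratic form in three or more variables is irreducible.
Therefore $\sigma(\xi)$ is injective for all complex $\xi\ne0$. In particular,
$D$ is overdetermined elliptic. The following consequences are standard.

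\begin{lemma}\label{lem_pot}
Let $g$ be analytic.

(a) In coordinates near any point, there are an integer $k$, analytic matrices
$A_i$ and analytic differential operators $R_i$ such that
\begin{equation}\label{prol}
\partial_i(jv)=A_i\,jv+R_iDv,\qquad jv:=(\partial^\beta v)_{|\beta|<k},
\end{equation}
for all distributions $v$.

(b) Solutions of $Dv=0$ are analytic. If $f$ has a potential near every point of
an open set $O$, then the germs of its potentials form a covering space of $O$.
\end{lemma}

\begin{proof}
The maximal minors of $\sigma(\xi)$ have no common complex zero except $0$. By
the Nullstellensatz and Cramer's rule, for large $k$ and $|\beta|=k$ we have
$\xi^\beta\,\mathrm{Id}=Q_\beta(\xi)\sigma(\xi)$ at the given point, with
$Q_\beta$ a homogeneous polynomial matrix. This expresses the surjectivity of a
linear map that depends analytically on $x$. Hence it holds nearby, with
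$Q_\beta$ analytic in $x$. Then $\partial^\beta-Q_\beta(x,\partial)D$ has order
less than $k$, which gives (a).

Solutions of $Dv=0$ are analytic by ellipticity. Let $v$ be such a solution near
a point $y$ of a coordinate ball on which \eqref{prol} holds. Integrating
\eqref{prol} along the line segments issued from $y$ extends $v$ analytically to
the whole ball. The equation $Dv=0$ persists by analytic continuation. So the
sheaf of solutions is locally constant. Two potentials of $f$ differ by a
solution, and (b) follows.
\end{proof}

\section{A light ray meeting a compact set once}

In this section, $g\in\mathcal G$ is only assumed to be smooth. Let
$M'=[a',b']\times N'\subset\Mi$, where $N'$ is a compact connected domain with
non-empty smooth boundary.

\begin{proposition}\label{pr_ray}
Let $K\ne\emptyset$ be a compact subset of the interior of $M'$. There is a null
geodesic segment $\gamma$ in $\Mi$, with endpoints as close to $\partial M'$ as
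we wish, such that

(a) $\gamma$ meets $K$ at exactly one point $x_0$;

(b) $K$ has a spacelike exterior normal $\xi^0$ at $x_0$ with
$\xi^0(\dot\gamma)=0$.
\end{proposition}

\begin{proof}
We write $J^+(K)$ and $I^+(K)$ for the causal and the chronological future of
$K$ in $\Mi$.

\emph{Step 1: a first arrival.} Let $E$ be the set of endpoints of future causal
Lipschitz curves in $M'$ that start in $K$. When parametrized by $t$, these
curves are uniformly Lipschitz. So $E$ is compact.

Assume first that $E$ meets $[a',b']\times\partial N'$. Let $p=(t_*,y_*)$ be a
point of the intersection with the least $t$. Every future causal curve from $K$
stays in the interior of $M'$ while $t<t_*$. Hence $(t,y_*)\notin J^+(K)$ for
$t<t_*$.

Otherwise, set $t_*=b'$. Future causal curves from $K$ now stay in $M'$ up to
time $b'$. So $J^+(K)\cap\{t=b'\}=E\cap\{t=b'\}$. This is a non-empty, compact,
proper subset of the connected set $\{b'\}\times N'$. Let $p$ be one of its
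boundary points.

In both cases, $p\in J^+(K)\cap\partial M'$, and $p$ is a limit of points
$p_j\notin J^+(K)$. Since $I^+(K)$ is open, $p\notin I^+(K)$.

A causal curve can be deformed to a timelike one with the same endpoints, unless
it is a null geodesic with no point conjugate to the initial one strictly before
the final one \cite[Propositions~10.46 and 10.48]{ON}. Therefore a null geodesic
joins $K$ to $p$. Extend it backwards until it hits $\partial M'$, and call the
result $\gamma_0$. No two points of $\gamma_0\cap K$ are conjugate along
$\gamma_0$, for then $p$ would lie in the chronological future of the earlier
one.

Let $\Gamma$ be a small connected neighborhood of $\gamma_0$ in the manifold of
light rays. Conjugate points cannot merge in a limit, so by compactness
\begin{equation}\label{noconj}
\text{no two points of $\gamma\cap K$ are conjugate along $\gamma$},
\qquad\gamma\in\Gamma.
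\end{equation}

\emph{Step 2: the shadow of $K$.} The set
$\mathcal K=\{\gamma\in\Gamma;\ \gamma\cap K\ne\emptyset\}$ is closed in
$\Gamma$ and contains $\gamma_0$. It is not all of $\Gamma$. Indeed, take a null
geodesic close to $\gamma_0$ through $p_j$, with $j$ large. It misses $K$ before
$p_j$ because $p_j\notin J^+(K)$, and what remains of it is close to $p$.

If all exterior normals of $\mathcal K$ annihilated $\mathcal H$, then (H2) and
Chow's theorem would give $\mathcal K=\Gamma$. Hence there are
$\gamma\in\mathcal K$ and a $C^2$ function $\Theta$ near $\gamma$ such that
\begin{equation}\label{Theta}
\Theta|_{\mathcal K}\le0,\qquad\Theta(\gamma)=0,\qquad
\mathrm d\Theta(\gamma)|_{\mathcal H}\ne0.
\end{equation}

\emph{Step 3: the points of contact.} Let $x_0=\gamma(s_0)\in K$. Trivialize the
bundle of null directions near $x_0$. Let $\gamma[x,\omega]\in\Gamma$ be the
geodesic through $x$ with direction $\omega$, so that
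$\gamma=\gamma[x_0,\omega_0]$. The function
$F(x,\omega)=\Theta(\gamma[x,\omega])$ is non-positive for $x\in K$ and vanishes
at $(x_0,\omega_0)$. Therefore $F_\omega=0$ there. With
$\xi^0=F_x(x_0,\omega_0)$, we get
\begin{equation}\label{dTheta}
\mathrm d\Theta(J)=\xi^0(J(s_0))\quad\text{for all null variations $J$ of
$\gamma$}.
\end{equation}
Taking $J=\dot\gamma$ gives $\xi^0(\dot\gamma)=0$. By \eqref{Theta}, $\xi^0$
does not vanish on $\dot\gamma^\perp$. A covector with these two properties is
spacelike. The function $F(\cdot,\omega_0)$ shows that it is an exterior normal
of $K$. This proves (b).

Suppose that also $\gamma(s_1)\in K$, $s_1\ne s_0$. Applying \eqref{dTheta} at
$s_1$, we see that $\mathrm d\Theta(J)=0$ when $J(s_1)=0$. The null variations
with $J(s_1)=0$ form a space of dimension $n$. By \eqref{noconj}, the map
$J\mapsto J(s_0)$ sends this space injectively into, and hence onto,
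$\dot\gamma(s_0)^\perp$. Then $\xi^0$ vanishes on $\dot\gamma(s_0)^\perp$, a
contradiction.
\end{proof}

\noindent\textbf{Remark.} Since $\Gamma$ can be taken arbitrarily small, we may
assume that $t<t_*+1$ on $\gamma$.

\section{S-injectivity for analytic metrics}

In this section, $g$ is analytic and all tensors are trace-free. Near a point
$x_0$, let $D^*$ be the formal adjoint of $D$ with respect to the Lebesgue
measure and some positive definite analytic fiber metrics. The operator $D^*D$
is elliptic. The next proposition and its proof are adapted from
\cite[Proposition~2]{SU}. For $m=0$, see \cite{S17}.

\begin{proposition}\label{pr_wf}
Let $\gamma$ be a null geodesic through $x_0$. Let $\xi^0$ be a spacelike
covector at $x_0$ with $\xi^0(\dot\gamma)=0$. There is a neighborhood $U$ of
$x_0$ with the following property. If $f\in\mathcal E'(U)$, $Lf=0$ near
$\gamma$, and $D^*f=0$ near $x_0$, then $(x_0,\xi^0)\notin\WF(f)$.
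\end{proposition}

\begin{proof}
Choose analytic coordinates in which $x_0=0$ and $g(0)$ is the Minkowski metric.
Choose an analytic orthonormal frame equal to the coordinate frame at $0$. For
$z\in\R^n$ near $0$ and $\omega\in S^{n-1}$, let $\gamma_{z,\omega}$ be the short
null geodesic through $(0,z)$ whose velocity there has components $(1,\omega)$
in that frame. Write $\gamma=\gamma_{0,\omega_0}$. The map
$(s,z)\mapsto\gamma_{z,\omega}(s)$ has differential $(s,z)\mapsto(s,z+s\omega)$
at $0$. It therefore has an analytic local inverse. Denote its second component
by $z(x,\omega)$.

Write $\xi=(\tau,\eta)$, so that $|\tau|<|\eta|$ near $\xi^0$. Set
\[
\Sigma=\{\vartheta\in S^{n-1};\ \tau^0+\vartheta\cdot\eta^0=0\}\ni\omega_0.
\]
For $\vartheta\in\Sigma$, let $\vartheta^\perp$ be its component orthogonal to
$\eta$, and define
\[
\omega(\xi)=-\frac{\tau\eta}{|\eta|^2}
+\Big(1-\frac{\tau^2}{|\eta|^2}\Big)^{1/2}
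\frac{\vartheta^\perp}{|\vartheta^\perp|},\qquad
\varphi(x,\xi)=z(x,\omega(\xi))\cdot\eta.
\]
These functions are analytic near $\xi=\xi^0$, and $\omega(\xi^0)=\vartheta$.
Moreover,
\[
\varphi_x(0,\xi)=(-\omega(\xi)\cdot\eta,\eta)=\xi.
\]
Hence there is a ball $U$ centered at $0$ such that
\begin{equation}\label{inj}
|\varphi_\xi(x,\xi)-\varphi_\xi(y,\xi)|\ge|x-y|/2,\qquad x,y\in U,
\end{equation}
for $\xi$ near $\xi^0$ and all $\vartheta$ in the compact set $\Sigma$.

Let $f$ be as in the statement. For some $\eps>0$, we have
$Lf(\gamma_{z,\omega})=0$ for $|z|<2\eps$, $|\omega-\omega_0|<2\eps$. Fix
$\vartheta\in\Sigma$ with $|\vartheta-\omega_0|<\eps$. Choose $\delta>0$ so small
that \eqref{inj} holds and $|\omega(\xi)-\omega_0|<2\eps$ for
$|\xi-\xi^0|\le2\delta$. Let $l_0$ be the order of $f$. Take cut-offs
$\chi_l(z,\xi)$, supported in $\{|z|<2\eps,\ |\xi-\xi^0|<2\delta\}$ and equal to
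$1$ on $\{|z|\le\eps,\ |\xi-\xi^0|\le\delta\}$, with
\[
|\partial^\beta\chi_l|\le(Cl)^{|\beta|},\qquad|\beta|\le l+l_0;
\]
see \cite[Theorem~1.4.2]{H}. The functions
$a_l(x,\xi)=\chi_l(z(x,\omega(\xi)),\xi)$ satisfy estimates of the same type.

Integrate $Lf(\gamma_{z,\omega(\xi)})$ against
$\chi_le^{-\ii\lambda z\cdot\eta}$ in $z$, and change the variables $(s,z)$ to
$x$. We obtain
\[
\int e^{-\ii\lambda\varphi(x,\xi)}a_l(x,\xi)\langle f(x),b(x,\xi)\rangle\dd x=0,
\]
where $b$ is analytic and $b(0,\xi^0)=(1,\vartheta)^m$. For real $(y,\zeta)$ near
$(0,\xi^0)$, it follows that
\begin{equation}\label{double}
\iint e^{\ii\lambda\Phi}a_l\langle f,b\rangle\dd\xi\dd x=0,\qquad
\Phi=\varphi(y,\xi)-\varphi(x,\xi)+\frac{\ii}2(\xi-\zeta)^2.
\end{equation}

Split $f=\chi f+(1-\chi)f$, where $\chi=1$ for $|x|\le\rho$ and $\chi=0$ for
$|x|\ge2\rho$, with $\rho\ll\min(\eps,\delta)$. Let $|y|\le\rho/2$ and
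$|\zeta-\xi^0|\le\delta/2$. On $\supp(1-\chi)$ we have $|\Phi_\xi|\ge\rho/4$ by
\eqref{inj}. Integrating by parts $l$ times in $\xi$, we see that $(1-\chi)f$
contributes $O(\lambda^{l_0}(Cl/\lambda)^l)$ for $l\le\lambda$. This is
exponentially small when $l$ is the integer part of $\lambda/(eC)$.

On $\supp\chi$, the region $|\xi-\xi^0|\ge\delta$ contributes an exponentially
small term because $\Im\Phi\ge\delta^2/8$ there. In the remaining region,
$a_l=1$. For $x=y$, the phase has the single critical point $\xi=\zeta$, with
Hessian $\ii\,\mathrm{Id}$. For small $\rho$, the complex stationary phase method
\cite[Theorem~2.8]{Sj} turns \eqref{double} into
\begin{equation}\label{FBI}
\int e^{\ii\lambda\psi(x,y,\zeta)}\langle f,B\rangle\chi\dd x
=O(e^{-\lambda/C}).
\end{equation}
Here $B$ is a classical analytic symbol, whose leading term at $(0,0,\xi^0)$ is a
non-zero multiple of $(1,\vartheta)^m$. The critical value $\psi$ satisfies
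\begin{align*}
\psi&=-\varphi_x(y,\zeta)\cdot(x-y)+O(|x-y|^2),\\
\Im\psi&=\tfrac12|\varphi_{\xi x}(y,\zeta)(x-y)|^2+O(|x-y|^3).
\end{align*}
After the change of parameter $\zeta\mapsto\varphi_x(y,\zeta)$, it is a phase as
in Lemma~\ref{lem_FBI}. For $m=0$, this completes the proof.

Let $m\ge1$. Test the equation $D^*f=0$ against
$e^{-\ii\lambda\zeta\cdot(x-y)-\lambda|x-y|^2/2}\chi$ and integrate by parts.
This gives more relations like \eqref{FBI}, whose leading terms are, up to a
constant, the rows of $\sigma(\xi^0)^*$. It remains to show that the common
kernel of all leading terms is trivial. Finitely many $\vartheta$ then have the
same property, and Lemma~\ref{lem_FBI} applies.

Let $u$ be in that kernel. As a polynomial, $u$ vanishes on an open piece of the
light cone of the Lorentzian space $\ker\xi^0$. That space has dimension
$n\ge3$, so its quadratic form is irreducible and divides $u|_{\ker\xi^0}$.
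Therefore $u$ is divisible by $\xi^0\cdot\theta$ modulo $g(\theta,\theta)$. In
other words, $u$ is in the range of $\sigma(\xi^0)$. Since also
$\sigma(\xi^0)^*u=0$, we get $u=0$.
\end{proof}

Let $K(f)$ be the closed set of points near which $f$ has no potential. It is
contained in $\supp f$, and equals it when $m=0$.

\begin{lemma}\label{lem_loc}
Let $\gamma$ be a null geodesic segment. Assume that $f=0$ near its endpoints,
$Lf=0$ near $\gamma$, and $\gamma\cap K(f)=\{x_0\}$. Then $K(f)$ has no spacelike
exterior normal $\xi^0$ at $x_0$ with $\xi^0(\dot\gamma)=0$.
\end{lemma}

\begin{proof}
Suppose that it has one, and let $U$ be as in Proposition~\ref{pr_wf}. Split
$\gamma$ into a short middle arc in $U$ around $x_0$, and two closed outer arcs
$\gamma_\pm$. The latter have disjoint simply connected neighborhoods $O_\pm$
that miss $K(f)$. By Lemma~\ref{lem_pot}(b), $f=Dv_\pm$ in $O_\pm$, with
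$v_\pm=0$ near the corresponding endpoint of $\gamma$. By local solvability of
elliptic systems, there is also a distribution $u\in\mathcal E'(U)$ with
$D^*Du=D^*f$ near $x_0$.

Choose $\chi_\pm\in C_0^\infty(O_\pm)$ equal to $1$ near $\gamma_\pm$, and
$\chi_0\in C_0^\infty(U)$ equal to $1$ near the middle arc. Set
\[
f_1=\chi_0\big(f-D(\chi_-v_-+\chi_+v_+)\big)-Du.
\]
The field in parentheses vanishes near $\gamma_\pm$, so the factor $\chi_0$ does
not change it near $\gamma$. Hence $Lf_1=0$ near $\gamma$. Near $x_0$ we have
$f_1=f-Du$ and $D^*f_1=0$. By Proposition~\ref{pr_wf},
\begin{equation}\label{wf1}
(x_0,\xi^0)\notin\WF(f_1).
\end{equation}
If $m=0$, this already contradicts (H1).

For $m\ge1$, we need a gauge in which the field vanishes on one side of a
hypersurface. Take the quadratic Taylor polynomial at $x_0$ of the function
defining $\xi^0$, and subtract $|x-x_0|^2$. This gives analytic coordinates on a
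cube $Q$ centered at $x_0$ in which
\[
\xi^0=\mathrm dx^n,\qquad K(f)\cap Q\subset\{x^n\le0\}.
\]
On $Q_+=Q\cap\{x^n>0\}$ we have $f=Dv$, again by Lemma~\ref{lem_pot}(b). By
\eqref{prol}, $W=jv$ solves there the linear ordinary differential equation
\begin{equation}\label{ode}
\partial_nW=A_nW+R_nf.
\end{equation}
An analytic fundamental matrix conjugates $\partial_n-A_n$ to $\partial_n$. So
$W$ extends to a distributional solution of \eqref{ode} on $Q$. Let $\tilde v$
be its component with $\beta=0$. Then $\tilde f=f-D\tilde v$ vanishes on $Q_+$.

By \eqref{prol} and \eqref{ode}, we have $(\partial_n-A_n)(W-ju)=R_nf_1$ near
$x_0$. The covector $\xi^0$ is not characteristic for $\partial_n$. By
\eqref{wf1} and (H3), $(x_0,\xi^0)$ is not in $\WF(W-ju)$, and in particular not
in $\WF(\tilde v-u)$. Since $\tilde f=f_1-D(\tilde v-u)$ near $x_0$, it is not in
$\WF(\tilde f)$ either. Now (H1) shows that $\tilde f=0$ near $x_0$. Thus
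$x_0\notin K(f)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_an}]
Let $f$ be supported in $M$, with $Lf=0$. Choose $M'$ containing $M$ in its
interior. If $K(f)\ne\emptyset$, then Proposition~\ref{pr_ray} gives a ray that
contradicts Lemma~\ref{lem_loc}. So $f$ has a potential near every point of
$\Mi$.

By Lemma~\ref{lem_pot}(b), the germs of potentials form a covering space of
$\Mi$. It has the section $v=0$ over the slab $\{t<a\}$. The inclusion of this
slab in $\Mi$ is a homotopy equivalence, so the section extends to a global
potential $v$. On the connected set $\Mi\setminus M$ we have $Dv=0$. Hence $v$ is
analytic there, and therefore zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By \cite{BS}, we can write $X=\R\times S$ smoothly, with $\mathrm dt$ timelike
and with Cauchy surfaces as level sets of $t$. Let $a<t<b$ on $\supp f$. The
points with $a-1\le t\le b+1$ that are causally related to $\supp f$ form a
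compact set. Choose $N$ so that its interior contains the projection of that set
to $S$, and then choose $N_1$. Since $S$ is connected and non-compact,
$\partial N_1\ne\emptyset$. A ray that meets $\supp f$ has one endpoint in
$\{t<a\}$ and the other in $\{t>b\}$. The integral over it is thus the integral
over the inextendible geodesic, and Theorem~\ref{thm_an} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm_gen}}

In \cite{SU}, generic injectivity follows from a stability estimate. No such
estimate holds for $L$, which does not see timelike singularities
\cite{LOSU2}. We use compactness instead. This is why we obtain a $G_\delta$ set
rather than an open one.

Let $H^r_M$ denote the symmetric tensor fields of class $H^r$ supported in $M$.
Fix $m$ and positive integers $r$, $k$. Set
\[
\delta(g,f)=\inf\big\{\|f-d_gv-gw\|_{H^{-r-1}};\ v\in H^{-r}_M,\
w\in H_M^{-r-1}\big\}.
\]
As an infimum of continuous functions, $\delta$ is upper semicontinuous on
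$\mathcal G\times H_M^{-r-1}$. Let $\mathcal B_{m,r,k}$ be the set of those
$g\in\mathcal G$ for which some $f\in H_M^{-r}$ satisfies
\[
\|f\|_{H^{-r}}\le1,\qquad L_gf=0,\qquad\delta(g,f)\ge1/k.
\]

This set is closed. Indeed, let $g_i\to g$, with corresponding fields $f_i$.
Along a subsequence, $f_i\to f$ in $H^{-r-1}$, where $\|f\|_{H^{-r}}\le1$. Then
$\delta(g,f)\ge1/k$. The endpoints of a ray lie in an open set. So a small
neighborhood of any ray of $g$ is a smooth limit of families of rays of $g_i$.
Therefore $L_gf=0$.

By Theorem~\ref{thm_an} and elliptic regularity for $D$, $\mathcal B_{m,r,k}$
contains no analytic metric. Analytic metrics are dense in $\mathcal G$. Hence
$\mathcal G_s=\mathcal G\setminus\bigcup\mathcal B_{m,r,k}$ is a dense $G_\delta$
set containing them.

Let $g\in\mathcal G_s$, and let $f$ be supported in $M$ with $L_gf=0$. Then
$f\in H_M^{-r}$ for some $r$, and $\delta(g,f)=0$. The elliptic estimate
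\[
\|v\|_{H^{-r}}\le C\|Dv\|_{H^{-r-1}}+C\|v\|_{H^{-r-1}},
\]
valid for trace-free $v\in H_M^{-r}$, shows that $D$ has closed range in
$H_M^{-r-1}$. So the trace-free part of $f$ equals $Dv$ with $v$ supported in
$M$. \qed

\section{Recovery of time-dependent potentials}

We first recall the standard reduction to the light ray transform. Set
$f=V_1-V_2$ in $M$, and $f=0$ outside $M$.

\begin{lemma}\label{lem_red}
If $\mathcal C_{V_1}=\mathcal C_{V_2}$ on the finite cylinder, or
$\Lambda_{V_1}=\Lambda_{V_2}$ on the infinite one, then $Lf=0$ on all rays.
\end{lemma}

\begin{proof}
Green's formula gives $\int_Mfu_1u_2\dd\mathrm{vol}=0$ whenever
$(\Box_g+V_j)u_j=0$. In the second case, we require that the boundary values be
in $C_0^\infty$, that $u_1=0$ for $t\ll0$, and that $u_2=0$ for $t\gg0$.

Let $\gamma$ be a ray. Take Gaussian beams along $\gamma$ \cite{R,OSSU}, and cut
them off near its endpoints. These are smooth functions $e_\lambda$, supported in
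a fixed compact set and bounded in $L^2$. They satisfy
$\|\Box_ge_\lambda\|_{L^2(M)}\to0$. Near $M$, the measures
$|e_\lambda|^2\dd\mathrm{vol}$ converge weakly to the affine parameter measure on
$\gamma$. In particular, $e_\lambda\to0$ weakly in $L^2(M)$.

Look for solutions $u_1=e_\lambda+r_1$ and $u_2=\bar e_\lambda+r_2$. In the
second case, we solve for $r_1$ forward and for $r_2$ backward in time, with zero
boundary values. In the first case, we embed $N_1$ in a closed manifold and
extend the lapse, the shift and the spatial metric of $g$. We then solve a Cauchy
problem, with the sources and potentials extended by zero outside $M$.

By the energy estimates, the solution operators map $L^2$ to $H^1$ on bounded
time intervals, so they are compact on $L^2$. The sources tend to zero weakly.
Hence $r_j\to0$ in $L^2$, and $\int_Mf|e_\lambda|^2\dd\mathrm{vol}\to0$. By
Fubini's theorem, almost every ray meets $\partial M$ in a set of measure zero.
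For such rays, the limit is $Lf(\gamma)$.
\end{proof}

Theorem~\ref{thm_C} follows from Lemma~\ref{lem_red} and Theorem~\ref{thm_gen}.
From now on, $M=\R\times N$.

\begin{proof}[Proof of Theorem~\ref{thm_DN}(a)]
Suppose that $K=\supp f$ is not empty. We may assume that $t\ge0$ on $K$. Some
future null geodesic joins a point of $K$ to a point $q\notin M$. Choose a
compact domain $N'$ with smooth boundary, containing $N$ in its interior, so that
$q\notin\R\times N'$. Passing to the component in which that geodesic starts, we
may assume that $N'$ is connected.

Apply Proposition~\ref{pr_ray} to $K\cap\{t\le t(q)+2\}$ and
$M'=[-1,t(q)+3]\times N'$. The first case of Step~1 occurs, with $t_*\le t(q)$.
By the remark after the proposition, the truncation does not change $K$ near the
resulting segment $\gamma$. The future endpoint of $\gamma$ is outside $M$. If
the past endpoint is not, then it is close to $\{t=-1\}$. In that case we extend
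$\gamma$ backwards until it leaves $M$, which adds no point of $K$. We have found
a ray that contradicts Lemmas~\ref{lem_loc} and \ref{lem_red}.
\end{proof}

In part (b) there may be no first arrival. We use instead a generic substitute
for the regularity condition of \cite{SU}. Set
\[
\Xi=\{(x,\xi);\ x\in M,\ \xi=(\tau,\eta),\ |\tau|\le|\eta|_h=1\}.
\]
Each such $\xi$ annihilates a timelike vector $\partial_t+Y$, so it is spacelike.
Call an admissible metric \emph{regular} if each $(x,\xi)\in\Xi$ has the
following property. There is a ray with $\gamma(0)=x$ and $\xi(\dot\gamma(0))=0$
such that the Jacobi field with $J(0)=0$, $J'(0)=\xi^\sharp$ satisfies
\begin{equation}\label{reg}
J(s)\notin\R\dot\gamma(s),\qquad s\ne0.
\end{equation}

\begin{lemma}\label{lem_reg}
The admissible metrics form an open set in the Whitney topology. If $n\ge3$, the
regular ones are open and dense in that set.
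\end{lemma}

\begin{proof}
Fix an admissible $g$, and consider the maximal null geodesic segments contained
in $M$. By admissibility and compactness, those that meet a given compact set
stay in a compact set. Each of them becomes a ray after an arbitrarily short
extension, and it suffices to use such rays in \eqref{reg}. Hence admissibility,
or regularity, at the points of $C_j=[j,j+1]\times N$ persists under
perturbations that are small on some compact set $C_j'$. The family $\{C_j'\}$
can be chosen locally finite. This proves both openness statements.

The Whitney topology has the Baire property. For density, it is therefore enough
to achieve \eqref{reg} on a small compact piece of $\Xi$ by a small compactly
supported perturbation. On that piece, choose $k=2n+2$ distinct null directions
annihilated by $\xi$, depending smoothly on $(x,\xi,g)$. This is possible because
$n\ge3$. They define rays $\gamma_1,\dots,\gamma_k$ on fixed parameter intervals,
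with Jacobi fields $J_i$. Condition \eqref{reg} holds for $0<|s|<\eps$, with a
uniform $\eps$. For $|s_i|\ge\eps$, set
\[
\Psi(g,x,\xi,s_1,\dots,s_k)=\big(J_i(s_i)\bmod\dot\gamma_i\big)_{i=1}^k
\in\R^{k(n-1)},
\]
using parallel frames of $\dot\gamma_i^\perp/\R\dot\gamma_i$.

We claim that the differential of $\Psi$ in $g$ is onto. Fix $i$, and choose $r$
between $0$ and $s_i$, close to $s_i$. Then $J_i(r)\notin\R\dot\gamma_i$, the
point $\gamma_i(r)$ is not conjugate to $\gamma_i(s_i)$, and it lies on none of
the other rays. Near $\gamma_i(r)$, take null Fermi coordinates, with $s$ along
the ray and with $y\in\R^{n-1}$ corresponding to the parallel frame. Add to $g$
the term $\chi(s)(By\cdot y)\,\mathrm ds^2$, cut off away from the ray, where $B$
is a symmetric matrix.

This term vanishes to second order on $\gamma_i$, so it changes neither the rays
nor the frames. It changes the curvature matrix in the Jacobi equation by
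$-\chi B$. The first variation of $J_i(s_i)$ is
\[
\int G(s_i,s)\chi(s)BJ_i(s)\dd s,
\]
where $G(\cdot,s)$ is the Jacobi matrix with $G=0$, $G'=\mathrm{Id}$ at $s$. The
matrix $G(s_i,r)$ is invertible. So this expression is onto as a function of $B$
when $\chi$ is concentrated near $r$. This proves the claim.

By compactness, there is a finite dimensional space of perturbations on which
$\Psi$ is a submersion. The remaining variables have dimension
$2n+1+k<k(n-1)$. By Sard's theorem, $\Psi$ has no zeros for almost all small
perturbations in that space. Then, for each $(x,\xi)$, one of the $k$ rays
satisfies \eqref{reg}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_DN}(b)]
First let $g$ be analytic and regular, and let $f\in L^\infty(M)$ satisfy $Lf=0$.
We use the following theorem from \cite{MST}, which extends the scalar case of
\cite[Proposition~2]{SU}. Let $L$ be an analytic double fibration transform with
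canonical relation $C$, and let $c=(\gamma,\zeta;x,\xi)\in C$. Assume that the
projection of $C$ to the variables $(\gamma,\zeta)$ is an immersion at $c$, and
that $c$ is the only point over $(\gamma,\zeta)$. Then, for compactly supported
$f$, $(\gamma,\zeta)\notin\WF(Lf)$ implies $(x,\xi)\notin\WF(f)$.

In our case we may cut $f$ off away from a given ray. The relation $C$ is
parametrized by the triples $(\gamma,s,\xi)$ with $\xi(\dot\gamma(s))=0$. The
corresponding $\zeta$ is the functional $I\mapsto\xi(I(s))$ on null variations.
Let $(x,\xi)\in\Xi$, and take a ray satisfying \eqref{reg}.

A vector in the kernel of the differential of the projection keeps $\gamma$
fixed, and satisfies $\dot\xi(I(0))+\dot s\,\xi(I'(0))=0$ for all $I$. Taking
$I(0)=0$ gives $\dot s=0$, since $\xi$ is spacelike. Then $\dot\xi=0$ as well.
Next, the Wronskian is constant, so $\zeta(I)=g(J',I)-g(J,I')$ along $\gamma$. If
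a point of $C$ with parameter $s_1$ lies over $(\gamma,\zeta)$, then $\zeta(I)=0$
whenever $I(s_1)=0$. This gives $J(s_1)\in\R\dot\gamma$, so $s_1=0$, and the
point is $c$. The theorem applies, and we get $\Xi\cap\WF(f)=\emptyset$.

Suppose that $f\neq0$. Let $F\subset N$ be the closure of the spatial projection
of $\supp f$. Near a boundary point of $F$, we can find a coordinate ball
$\{|y-y_0|\le\rho\}$ with $y_0\notin F$, and a point $(t_0,y_1)\in\supp f$ with
$|y_1-y_0|<\rho$. Minimize $|y-y_0|^2+\eps^2(t-t_0)^2$ on the part of $\supp f$
over that ball. The minimum is less than $\rho^2$, so it gives an exterior normal
$(\tau,\eta)$ with
\[
|\tau|\le2\eps\rho,\qquad|\eta|\ge2\operatorname{dist}(y_0,F).
\]
For small $\eps$, a positive multiple of it is in $\Xi$. This contradicts (H1).
Thus $L_g$ is injective on $L^\infty(M)$.

By Lemma~\ref{lem_reg} and Whitney's approximation theorem, the analytic regular
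metrics are dense among the admissible ones. Let $\{\phi_j\}$ be dense in
$L^1(M)$, with respect to a fixed smooth measure. For each $j$ and $k$, consider
the admissible $g$ for which some $f$ satisfies
\[
\|f\|_{L^\infty(M)}\le1,\qquad L_gf=0,\qquad\Big|\int f\phi_j\Big|\ge1/k.
\]
By weak$^*$ compactness, and as in Section~5, this set is closed. It contains no
analytic regular metric, so it is nowhere dense. Outside the union of these sets,
$L_g$ is injective on $L^\infty(M)$. Lemma~\ref{lem_red} completes the proof.
\end{proof}

\end{document}
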